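\documentclass[12pt,parskip=half]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ft}{\mathfrak t}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
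\newcommand{\cG}{\mathcal G}
\newcommand{\cA}{\mathcal A}
\newcommand{\Rc}{\mathcal Rc}
\newcommand{\Sc}{\mathcal Sc}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Compact Generalised Ricci Flat Manifolds with Generic Holonomy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Abstract}

We prove that there are compact generalised Ricci flat manifolds with generic holonomy. More precisely, we construct compact simply connected steady gradient generalised Ricci solitons for which both Bismut connections have holonomy group $\SO(n)$. They exist for $n=8$ and for every $n\geq 42$, and their symmetry groups are finite. The example in dimension eight lives on $\SU(3)$ and is explicit. The construction uses a decomposition along Lie algebras of generalised vector fields which resembles the Gauß-Codazzi decomposition of generalised geometry for hypersurfaces. We assemble the examples from pieces which are not generalised Ricci flat, and cancel their intrinsic curvature against exterior curvature.

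\textit{MSc classification}: 53D18, 53C29, 53C25.

\textit{Key words:} generalised metrics, Bismut connection, holonomy, generalised Ricci solitons, exterior curvature

\section{Introduction}

It is an old open problem whether a compact Ricci flat manifold of dimension $n>1$ can have holonomy group $\SO(n)$, see \cite{Besse}. In this paper we solve the corresponding problem in generalised geometry.

A Riemannian generalised metric on an exact Courant algebroid over $M$, together with an exact divergence operator, amounts to a Riemannian metric $g$, a closed three-form $H$ and a function $f$, the dilaton. The triple $(g,H,f)$ is \emph{generalised Ricci flat} if
\begin{equation}\label{soliton}
 \mathrm{Rc}-\tfrac14H^2+\nabla^2f=0,\qquad \dd^*H+i_{\operatorname{grad}f}H=0 .
\end{equation}
These are also the equations of a steady gradient soliton of the generalised Ricci flow \cite{GFS}. The mixed-type parts of every generalised Levi-Civita connection are the Bismut connections $\nabla^\pm=\nabla\pm\frac12H$. The question is thus whether \eqref{soliton} has a compact solution for which $\nabla^\pm$ have holonomy $\SO(n)$.

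Many compact solutions with $H\neq0$ are known. There are the Bismut flat Lie groups, the homogeneous spaces of Podestà-Raffero \cite{PR} and Lauret-Will \cite{LW}, and the solitons on $S^3$ and on Hopf surfaces of Streets and Ustinovskiy \cite{St,SU}. Recently, inhomogeneous Bismut Hermitian-Einstein manifolds have been added to the list, see \cite{BCFM} and the references there. All of these have a Bismut parallel vector field or complex structure, and we know of no compact example in the literature with holonomy $\SO(n)$.

The two usual ways of solving \eqref{soliton} cannot give such an example. A special geometric structure reduces the holonomy by definition. Continuous symmetry does so too: on a compact solution with $b_2(M)=0$, every Killing field preserving $H$ is a sum of Bismut parallel vector fields (Proposition \ref{killing}). Moreover, Chen, Yu, Chen and Ni \cite{CYCN} have shown that every left-invariant solution on a compact simple Lie group is bi-invariant and Bismut flat. Our main result is the following.

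\begin{theorem}\label{main}
Let $G=\SU(3)$, or let $G=\SU(2)^k\times\SU(3)^l$, where
\[
 k\geq5,\ l=0,\qquad\text{or}\qquad k\in\{1,4,5,6,\dots\},\ l\geq2,\qquad\text{or}\qquad k=0,\ l\geq4 .
\]
Then the manifold $G$ carries a solution $(g,H,f)$ of \eqref{soliton} with $[H]\neq0$ such that
\begin{enumerate}[label=(\roman*)]
 \item on every non-empty connected open set, both $\nabla^+$ and $\nabla^-$ have holonomy group $\SO(n)$, where $n=\dim G$, and
 \item the group of isometries of $g$ preserving $H$ is finite.
\end{enumerate}
In particular, compact simply connected solutions with these properties exist in dimension $8$ and in every dimension $n\geq42$.
\end{theorem}

By (i), these solutions admit no compatible generalised Kähler, pluriclosed, $G_2$- or $\mathrm{Spin}(7)$-structure, even locally. The theorem says nothing about the classical case $H=0$, or about solutions with constant dilaton. In dimension four there is no example with $H\neq0$ (Remark \ref{four}). Finitely many other dimensions, among them $3,5,6,7$, are left open.

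Section \ref{secsym} contains a formula for the generalised Ricci tensor and the statement on Killing fields. In section \ref{secdouble}, we consider constant generalised metrics on the Courant algebroid $G\times(\fg\oplus\fg)$. That \eqref{soliton} is algebraic for such metrics is known. Tseytlin \cite{Ts} derived the equation for symmetric couplings, found solutions attached to subalgebras of $\fg$, and showed that $\SU(2)$ has no others. The formulation by Courant algebroids is due to Ševera and Valach \cite{SV}. Solutions on products of groups were found by Georgiou and Sfetsos \cite{GS} and identified with coset models, see also \cite{GPS}. The task is to find solutions which retain no such structure.

The idea we use for this has an analogue in the exterior generalised geometry of Cortés and Schiller \cite{CS}. They split a Courant algebroid along a hypersurface into tangential and normal parts, both invariant under the generalised metric $\cG$. The mixed-type second fundamental form is $\frac12[n_\pm,\cG]$, where $n_\pm$ are the lifts of the unit normal. Gauß and Codazzi equations then express the ambient curvature by intrinsic and exterior terms. We apply their terminology to $\cG$-invariant splittings of $\fg\oplus\fg$. Here the generalised Ricci tensor is quadratic in the tensors $\frac12[v,\cG]$ (Proposition \ref{ricci}). We choose the splitting so that all components with a normal entry vanish identically. Only Gauß equations remain (Lemma \ref{gausscodazzi}).

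In section \ref{secsu3}, this leaves a single quadratic equation on $\SU(3)$. The outcome, proved in Theorem \ref{su3thm}, can be stated as follows.

\begin{theorem}
Write $\su(3)=\ft\oplus\fm$, where $\ft$ consists of the diagonal matrices and $\fm=\ft^\perp$ is identified with $\CC^3$ as in section \ref{secsu3}. Let $(h_1,h_2)$ and $(u_1,\dots,u_6)$ be orthonormal bases of $\ft$ and $\fm$. Let $U\in\SU(3)$ have all entries of modulus $1/\sqrt3$, and let $\exp\theta=(3+\sqrt{17})/4$. Then the metric on $\SU(3)$ with the orthonormal frame
\[
 h_1^L,\quad h_2^L,\quad \cosh(\theta/2)\,u_i^L-\sinh(\theta/2)\,(Uu_i)^R\quad(i=1,\dots,6)
\]
belongs to a solution of \eqref{soliton} for which $\nabla^\pm$ have holonomy $\SO(8)$.
\end{theorem}

Section \ref{secchain} provides the other examples. They consist of copies of $\so(3)\oplus\so(3)$ arranged along the edges of a graph. The exterior curvature of each copy is produced by its neighbours, and its sign is opposite to that of the intrinsic term. This lets us solve the Gauß equations by a degree argument, which is given as an appendix in section \ref{secapp}.

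\subsection{Notation and Conventions}

Our conventions are those of \cite{CS,GFS}. The pairing on $TM\oplus T^*M$ is $\langle X+\xi,Y+\eta\rangle=\frac12(\xi(Y)+\eta(X))$, and $\pi$ is the anchor. We write $\cG$ both for a generalised metric and for its endomorphism, $E_\pm$ for the eigenbundles, and $v_\pm$ for the components of $v$. The anchor restricts to isometries $(E_\pm,\cG)\to(TM,g)$. We put $g(\nabla^\pm_XY,Z)=g(\nabla_XY,Z)\pm\frac12H(X,Y,Z)$ and $H^2(X,Y)=H(X,\cdot,\cdot)_{ij}H(Y,\cdot,\cdot)^{ij}$. We use Hitchin's formula \cite{Hi}, see also \cite[Chapter 3]{GFS}:
\begin{equation}\label{hitchin}
 \nabla^+_{\pi a}\pi b=\pi[a,b]_+,\qquad \nabla^-_{\pi b}\pi a=\pi[b,a]_-,\qquad a\in\Gamma(E_-),\ b\in\Gamma(E_+).
\end{equation}
Left- and right-invariant vector fields are denoted by $x^L$ and $x^R$. For a Euclidean vector space $V$, we identify $\so(V)$ with $\Lambda^2V$.

\section{Symmetries of Generalised Ricci Flat Manifolds}\label{secsym}

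Let $g$ be a Riemannian metric, $H$ a closed three-form and $f$ a function on a connected oriented manifold $M$. Put $\mu=e^{-f}\mathrm{vol}_g$, so that $\dv_\mu Y=\dv_gY-Y(f)$. The Ricci tensor $\mathrm{Rc}^+(Z,Y)=\tr(X\mapsto R^+(X,Z)Y)$ of $\nabla^+$ equals $\mathrm{Rc}-\frac14H^2-\frac12\dd^*H$. Hence \eqref{soliton} is the vanishing of
\[
 \Rc:=\mathrm{Rc}^++\nabla^+\dd f .
\]
The following expression is the one on which \cite[Section 3]{SV} is based.

\begin{lemma}\label{riccilemma}
For all vector fields $Y,Z$,
\[
 \Rc(Z,Y)=\dv_\mu(\nabla^+_ZY)-Z(\dv_\mu Y)-\tr(\nabla^+Y\circ\nabla^-Z).
\]
\end{lemma}
\begin{proof}
Since $\nabla^+_ZX+[X,Z]=\nabla^-_XZ$, we have
\[
 R^+(X,Z)Y=\nabla^+_X(\nabla^+_ZY)-\big(\nabla^+_Z(\nabla^+Y)\big)X-\nabla^+_{\nabla^-_XZ}Y .
\]
Take the trace over $X$ and use $\tr\nabla^+Y=\dv_gY$. Replacing $\dv_g$ by $\dv_\mu$ adds $Z(Y(f))-(\nabla^+_ZY)(f)=(\nabla^+_Z\dd f)(Y)$.
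\end{proof}

The next statement is the geometric form of a familiar principle of conformal field theory, the splitting of a conserved current into chiral parts. A version for constant $f$ is used in \cite{CYCN}.

\begin{proposition}\label{killing}
Let $(g,H,f)$ solve \eqref{soliton} on a compact manifold, and let $X$ be a Killing field for which $i_XH$ is exact. Then $X=Y+Z$ with $\nabla^+Y=0$ and $\nabla^-Z=0$.
\end{proposition}
\begin{proof}
Write $i_XH=\dd\xi$. After adding an exact form to $\xi$, we may assume that $\dv_\mu(X+\xi^\sharp)=0$. Put $Y=\frac12(X+\xi^\sharp)$ and $Z=\frac12(X-\xi^\sharp)$. For tangent vectors $S,T$,
\[
 g(\nabla^+_SY,T)+g(\nabla^-_TZ,S)=\tfrac12\,(L_Xg+\dd\xi-i_XH)(S,T)=0 .
\]
So $\nabla^-Z$ is minus the adjoint of $\nabla^+Y$, and Lemma \ref{riccilemma} gives $0=\dv_\mu(\nabla^+_ZY)+|\nabla^+Y|^2$. Now integrate against $\mu$.
\end{proof}

\begin{corollary}\label{finite}
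Let $(g,H,f)$ solve \eqref{soliton} on a compact manifold of dimension $n\geq2$ with $b_2(M)=0$. If $\nabla^\pm$ both have holonomy $\SO(n)$, then the group of isometries preserving $H$ is finite.
\end{corollary}
\begin{proof}
This is a compact Lie group. For $X$ in its Lie algebra, $i_XH$ is closed, hence exact. There are no non-zero $\nabla^\pm$-parallel vector fields, so $X=0$.
\end{proof}

\begin{remark}\label{four}
On a compact oriented four-dimensional solution with $H\neq0$, the one-form $e^{-f}{*H}$ is closed and pairs non-trivially with $[H]$. Its class contains a form $\xi\neq0$ with $\dv_\mu\xi^\sharp=0$. The weighted Bochner formula gives $\int(|\nabla\xi|^2+\frac14H^2(\xi^\sharp,\xi^\sharp))\mu=0$. Thus $\nabla^\pm\xi=0$, and the holonomy is reducible.
\end{remark}

\section{Exterior Geometry on the Double}\label{secdouble}

\subsection{Constant Generalised Metrics}

Let $G$ be a compact simply connected Lie group of dimension $n>0$, and $(\cdot,\cdot)$ an invariant inner product on its Lie algebra $\fg$. The \emph{double} $\fd=\fg^+\oplus\fg^-$ is the sum of two copies of $\fg$, with the pairing
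\[
 \langle(x,y),(x',y')\rangle=(x,x')-(y,y').
\]
The trivial bundle $E=G\times\fd$ is an exact Courant algebroid, see \cite[Section 2.1]{SV}. Its anchor is $\pi(x,y)=x^L-y^R$, and the bracket of constant sections is the Lie bracket of $\fd$.

An orthogonal splitting $\fd=V_+\oplus V_-$ into a positive and a negative definite subspace defines a \emph{constant generalised metric} $\cG$ with $E_\pm=G\times V_\pm$. It gives a pair $(g,H)$ on $G$, which in general is neither left- nor right-invariant. We define $f$ by requiring that $\mu=e^{-f}\mathrm{vol}_g$ be the Haar measure. The splitting $V_\pm=\fg^\pm$ gives a generalised metric $\cG_0$, for which $g$ is bi-invariant and $H=-([\cdot,\cdot],\cdot)$. As $[H]$ depends only on $E$, it is non-zero for every $\cG$.

\begin{definition}[Shape Tensor]
The \emph{shape tensor} in the direction $v\in\fd$ is the endomorphism
\[
 \cA_v u=[u_-,v]_++[u_+,v]_-,\qquad u\in\fd .
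\]
\end{definition}
For $v=n_\pm$, this is the formula for the mixed-type shape tensor of a hypersurface in \cite{CS}. As in that case, $\cG(\cA_v\cdot,\cdot)=\frac12[v,\cG]$. Note that $\cA_v=-\frac12(\ad_v-\cG\ad_v\cG)$ interchanges $V_+$ and $V_-$, and is skew for $\langle\cdot,\cdot\rangle$.

From now on we write $\Rc(a,b)$ for $\Rc(\pi a,\pi b)$. In terms of shape tensors, the formula of \cite[Section 3]{SV} reads as follows.

\begin{proposition}\label{ricci}
For $a\in V_-$ and $b\in V_+$, we have $\Rc(a,b)=-\frac12\tr(\cA_a\cA_b)$.
\end{proposition}
\begin{proof}
The vector fields in $\pi(\fd)$ preserve $\mu$, and $\nabla^+_{\pi a}\pi b\in\pi(\fd)$ by \eqref{hitchin}. So the first two terms in Lemma \ref{riccilemma} vanish. Again by \eqref{hitchin}, $\nabla^-\pi a$ maps $\pi b'$ to $\pi\cA_ab'$ for $b'\in V_+$, and $\nabla^+\pi b$ maps $\pi a'$ to $\pi\cA_ba'$ for $a'\in V_-$. Hence $\Rc(a,b)=-\tr_{V_+}(\cA_b\cA_a)$. This trace equals $\tr_{V_-}(\cA_a\cA_b)$ by cyclicity, and $\tr_{V_+}(\cA_a\cA_b)$ by taking adjoints.
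\end{proof}

\subsection{Gauß and Codazzi Equations}

Let $\fe\subset\fd$ be a $\cG$-invariant subalgebra. For $v\in\fe$, both $\ad_v$ and $\cG$ preserve the splitting $\fd=\fe\oplus\fe^\perp$. The tensor $\Rc_\fe(a,b):=-\frac12\tr_\fe(\cA_a\cA_b)$ depends only on $\fe$ and its induced generalised metric. Proposition \ref{ricci} therefore gives the \emph{Gauß equation}
\begin{equation}\label{gauss}
 \Rc(a,b)=\Rc_\fe(a,b)-\tfrac12\tr_{\fe^\perp}(\cA_a\cA_b),\qquad a\in\fe\cap V_-,\ b\in\fe\cap V_+ .
\end{equation}
We also have to control the components with normal entries. We do so for the following metrics.

\begin{definition}[Boost]
Let $(u_i)$ in $\fg^+$ and $(\bar u_i)$ in $\fg^-$ be $(\cdot,\cdot)$-orthonormal families with the same ordered index set, and let $\theta_i>0$. Put $c_i=\cosh(\theta_i/2)$, $s_i=\sinh(\theta_i/2)$ and
\[
 w_i^+=c_iu_i+s_i\bar u_i,\qquad w_i^-=s_iu_i+c_i\bar u_i .
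\]
Let $\fn_\pm\subset\fg^\pm$ be the orthogonal complements of the two families. The associated \emph{boost} is the constant generalised metric with $V_\pm=\spn\{w_i^\pm\}\oplus\fn_\pm$. We call the $w_i^\pm$ \emph{tangential} and the elements of $\fn_\pm$ \emph{normal}.
\end{definition}

Put $x_i=\sinh\theta_i$, $y_i=\cosh\theta_i$ and $r_i=y_i-1$. We define a symmetric endomorphism $P$ of $\fg^+$ and a bilinear form $F$ on $\fg^+\times\fg^-$ by
\begin{equation}\label{PF}
\begin{split}
 Pv&=-\sum_ir_i\ad_{u_i}^2v+\sum_{i<j}r_ir_j\,(v,[u_i,u_j])\,[u_i,u_j],\\
 F(v,\bar v)&=\sum_{i<j}x_ix_j\,(v,[u_i,u_j])\,(\bar v,[\bar u_i,\bar u_j]).
\end{split}
\end{equation}
The endomorphism $\bar P$ of $\fg^-$ is defined like $P$, with $\bar u_i$ in place of $u_i$.

\begin{lemma}[Gauß-Codazzi Equations of a Boost]\label{gausscodazzi}
Assume that there are real numbers $\rho_i,\bar\rho_i,\phi_i$ such that
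\begin{equation}\label{codazzi}
 Pu_i=\rho_iu_i,\qquad \bar P\bar u_i=\bar\rho_i\bar u_i,\qquad F(v,\bar v)=\sum_i\phi_i\,(v,u_i)(\bar v,\bar u_i).
\end{equation}
Then $\Rc$ vanishes whenever one of its entries is normal, and
\[
 \Rc(w_i^-,w_j^+)=\tfrac14\big(2y_i\phi_i-x_i(\rho_i+\bar\rho_i)\big)\,\delta_{ij}.
\]
\end{lemma}
\begin{proof}
Let $Q(v,v')=\tr(\cA_v\cA_{v'})$. The $\cG$-adjoint of $\ad_v$ is $-\cG\ad_v\cG$. Hence
\[
 2Q(v,v')=\tr(\ad_v\ad_{v'})+B_\cG(v,v'),\qquad
 B_\cG(v,v')=\sum_{\alpha,\beta}\langle v,[z_\alpha,z_\beta]\rangle\langle v',[z_\alpha,z_\beta]\rangle,
\]
where $(z_\alpha)$ is a $\cG$-orthonormal basis of $\fd$. The shape tensors of $\cG_0$ vanish, so $2Q=B_\cG-B_{\cG_0}$. The form $B_\cG$ is quadratic in the tensor $\cG^{-1}=\sum z_\alpha\otimes z_\alpha$, and
\[
 \cG^{-1}=\cG_0^{-1}+\sum_ir_i(u_i\otimes u_i+\bar u_i\otimes\bar u_i)+\sum_ix_i(u_i\otimes\bar u_i+\bar u_i\otimes u_i).
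\]
Insert this and use that $\fg^\pm$ are orthogonal ideals. We find that $Q$ equals $(P\cdot,\cdot)$ on $\fg^+\times\fg^+$, $(\bar P\cdot,\cdot)$ on $\fg^-\times\fg^-$, and $-F$ on $\fg^+\times\fg^-$.

By \eqref{codazzi}, the spaces $\fn_+$, $\fn_-$ and the planes $\spn\{u_i,\bar u_i\}$ are pairwise $Q$-orthogonal. Finally,
\[
 Q(w_i^-,w_i^+)=c_is_i(\rho_i+\bar\rho_i)-(c_i^2+s_i^2)\phi_i=\tfrac12x_i(\rho_i+\bar\rho_i)-y_i\phi_i .
\]
The claim follows from Proposition \ref{ricci}.
\end{proof}

\subsection{Holonomy}

For $a\in V_-$ define $A_a\in\so(V_+)$ by $A_ab=[a,b]_+$. Equivalently,
\begin{equation}\label{Aa}
 \langle A_ab,b'\rangle=\langle a,[b,b']\rangle,\qquad b,b'\in V_+ .
\end{equation}
Let $\fa_+\subset\so(V_+)$ be the Lie algebra generated by the $A_a$. Exchanging the roles of $V_+$ and $V_-$ defines $\fa_-\subset\so(V_-)$. For a boost, this amounts to exchanging $\fg^+$ with $\fg^-$ and $u_i$ with $\bar u_i$.

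\begin{proposition}\label{holonomy}
Let $n\geq6$. If $\fa_\pm=\so(V_\pm)$, then $\nabla^\pm$ has holonomy group $\SO(n)$ on every non-empty connected open set $O\subset G$.
\end{proposition}
\begin{proof}
We treat $\nabla^+$. Identify vector fields on $O$ with $V_+$-valued functions by means of $\pi$. By \eqref{hitchin}, $\nabla^+_{\pi a}=\pi a+A_a$ for $a\in V_-$.

The holonomy algebras form a parallel subbundle $\mathfrak h\subset\so(TO)$, in which the curvature takes its values. So the operators $\nabla^+_X+B$, with $X$ a vector field and $B\in\Gamma(\mathfrak h)$, form a Lie algebra $\mathcal D$. The map $(v,A)\mapsto\pi v+A$ is a representation of the Lie algebra $\fd\oplus\so(V_+)$ by differential operators. It maps the subalgebra $\mathfrak l$ generated by the pairs $(a,A_a)$ into $\mathcal D$.

The projection $\mathfrak l\to\so(V_+)$ is onto by assumption. Hence $\mathfrak l\cap\so(V_+)$ is an ideal of $\so(V_+)$. It is non-zero, because $\dim\mathfrak l\geq n(n-1)/2>2n=\dim\fd$. As $\so(V_+)$ is simple, it is contained in $\mathfrak l$. Thus every $A\in\so(V_+)$ is of the form $\nabla^+_X+B$. Comparing symbols gives $X=0$, so $\mathfrak h=\so(TO)$. Since $O$ is orientable, the claim follows.
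\end{proof}

To verify the hypothesis, we use an elementary fact.

\begin{lemma}\label{growth}
Let $\fa\subset\so(V)$ be a subalgebra containing $\so(W_0)$, where $W_0\subset V$ and $\dim W_0\geq3$. Then $\fa$ contains $\so(W)$, where $W$ is the smallest $\fa$-invariant subspace containing $W_0$.
\end{lemma}
\begin{proof}
Let $A\in\fa$, let $z_1\in W_0$ be a unit vector, and let $v_1$ be the component of $Az_1$ in $W_0^\perp$. By induction it is enough to show $\so(W_0+\R v_1)\subset\fa$. Extend $z_1$ to an orthonormal basis $(z_i)$ of $W_0$. After subtracting an element of $\so(W_0)$, we have $A=\sum z_i\wedge v_i+A'$ with $v_i\in W_0^\perp$ and $A'\in\so(W_0^\perp)$. Then
\[
 [z_2\wedge z_3,[z_1\wedge z_2,A]]=\pm z_3\wedge v_1 .
\]
Together with $\so(W_0)$, this element generates $\so(W_0+\R v_1)$.
\end{proof}

\section{An Explicit Example in Dimension Eight}\label{secsu3}

Let $\fg=\su(3)$ with $(v,v')=-\frac12\tr(vv')$. Let $\ft$ be the diagonal subalgebra and $\fm=\ft^\perp$. We identify $\zeta\in\CC^3$ with
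\[
 Z-Z^*\in\fm,\qquad Z=\zeta_1E_{23}+\zeta_2E_{31}+\zeta_3E_{12},
\]
where the $E_{ij}$ are the matrix units. This is an isometry. For $\xi,\zeta,\eta\in\fm$ and $h=i\diag(t_1,t_2,t_3)\in\ft$, matrix multiplication gives
\begin{equation}\label{su3br}
 (\xi,[\zeta,\eta])=-\re\det(\xi,\zeta,\eta),\qquad [h,\zeta]=D_h\zeta,
\end{equation}
with $D_h=i\diag(t_2-t_3,t_3-t_1,t_1-t_2)$. The map $h\mapsto D_h$ is a bijection onto the trace-free imaginary diagonal matrices.

Fix $U\in\SU(3)$ with all entries of modulus $1/\sqrt3$, for instance a suitable multiple of the Fourier matrix. We let it act on $\fm=\CC^3$ by the standard representation. It preserves the three-form in \eqref{su3br}, and
\begin{equation}\label{unbiased}
 \tr_\CC(D_hU^{-1}D_{h'}U)=\tfrac13\tr_\CC(D_h)\tr_\CC(D_{h'})=0,\qquad h,h'\in\ft .
\end{equation}
This is the classical way of obtaining orthogonal Cartan subalgebras, cf.\ \cite{KT}.

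\begin{theorem}\label{su3thm}
Let $(u_i)$ be an orthonormal basis of $\fm$, let $\bar u_i=Uu_i$, and let all $\theta_i$ be equal to $\theta=\log\frac{3+\sqrt{17}}4$. The associated boost is generalised Ricci flat, and $\fa_\pm=\so(V_\pm)$.
\end{theorem}
\begin{proof}
We drop the index from $x_i,y_i,r_i,c_i,s_i$.

\emph{Ricci flatness.} For $v\in\fg$ let $\omega_v=(v,[\cdot,\cdot])|_{\fm\times\fm}$. On two-forms we use the product $\omega\cdot\omega'=\sum_{i<j}\omega(u_i,u_j)\omega'(u_i,u_j)$. By \eqref{su3br}, $\omega_\xi$ has type $(2,0)+(0,2)$ for $\xi\in\fm$, and $\omega_h$ has type $(1,1)$ for $h\in\ft$. Forms of these two types are orthogonal. Moreover,
\[
 \omega_\xi\cdot\omega_{\xi'}=2(\xi,\xi'),\qquad U^*\omega_{U\xi}=\omega_\xi,\qquad \omega_h\cdot U^*\omega_{h'}=0,
\]
where $U^*$ is the pullback and the last equation is \eqref{unbiased}. As $F(v,\bar v)=x^2\,\omega_v\cdot U^*\omega_{\bar v}$, the form $F$ is as in \eqref{codazzi}, with $\phi_i=2x^2$.

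The Casimir operator of $\fg$ acts on $\fg$ as $12$, and that of $\ft$ acts on $\fm$ as $4$. So $-\sum\ad_{u_i}^2$ acts on $\fm$ as $8$. The second sum in the definition of $P$ belongs to the bilinear form $r^2\omega_v\cdot\omega_{v'}$, and thus acts on $\fm$ as $2r^2$. The same applies to $\bar P$. Hence \eqref{codazzi} holds with $\rho_i=\bar\rho_i=8r+2r^2$.

By Lemma \ref{gausscodazzi}, $\Rc=0$ if and only if $xy=4r+r^2$. Since $x^2=2r+r^2$, this means $x(y-x)=2r$. With $\tau=\exp\theta>1$ it becomes $(\tau^2-1)/(2\tau^2)=(\tau-1)^2/\tau$, that is, $2\tau^2-3\tau-1=0$. This holds by the choice of $\theta$.

\emph{Holonomy.} Put $w^+(\zeta)=(c\zeta,sU\zeta)$ and $w^-(\zeta)=(s\zeta,cU\zeta)$. We identify $W_0=w^+(\fm)$ with $\CC^3$. Then $V_+=W_0\oplus\fn_+$, and $\fn_\pm$ are copies of $\ft$.

For $h\in\fn_-$, formula \eqref{Aa} shows that $A_h$ vanishes on $\fn_+$ and equals $-s^2U^{-1}D_hU$ on $W_0$. These endomorphisms form an abelian subalgebra $\ft'\subset\fa_+$. Its weight spaces in $W_0$ are the complex lines $\ell_1,\ell_2,\ell_3$ spanned by the columns of $U^{-1}$. The weights $\lambda_j$ have sum zero, and the six linear forms $\pm\lambda_j$ are distinct.

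Now let $\xi\in\ell_1$ and $A=A_{w^-(\xi)}$. For $h,h'\in\fn_+$ we have $\langle Ah,h'\rangle=0$ and
\begin{align}
 \langle Aw^+(\zeta),w^+(\eta)\rangle&=-cs(c-s)\re\det(\xi,\zeta,\eta),\label{part1}\\
 \langle Ah,w^+(\eta)\rangle&=-cs\,(D_h\xi,\eta).\label{part2}
\end{align}
The part \eqref{part1} of $A$ has the $\ft'$-weights $\pm(\lambda_2+\lambda_3)=\mp\lambda_1$. The entries of $\xi$ have equal modulus and $D_h$ is trace-free, so $D_h\xi\in\ell_2\oplus\ell_3$. Hence the weights of the part \eqref{part2} lie in $\{\pm\lambda_2,\pm\lambda_3\}$. As $\fa_+$ is a $\ft'$-module, it contains both parts separately. The same argument applies to $\ell_2$ and $\ell_3$.

Thus $\fa_+$ contains all forms $\re\det(\xi,\cdot,\cdot)$ on $W_0$. They span the orthogonal complement of $\mathfrak u(3)$ in $\so(6)$. The subalgebra generated by this complement is an ideal, so it is all of $\so(6)=\so(W_0)$. By \eqref{part2}, no non-zero vector of $\fn_+$ is orthogonal to $\fa_+W_0$. Lemma \ref{growth} now gives $\fa_+=\so(V_+)$. Exchanging $\fg^+$ and $\fg^-$ replaces $U$ by $U^{-1}$, which satisfies the same assumptions. So $\fa_-=\so(V_-)$ as well.
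\end{proof}

\section{Examples from Chains}\label{secchain}

\subsection{Blocks}

Let $\fb$ be a compact semisimple Lie algebra with an invariant inner product. A \emph{triple} in $\fb$ is an orthonormal system $u=(u_1,u_2,u_3)$ with $[u_1,u_2]=u_3$, $[u_2,u_3]=u_1$ and $[u_3,u_1]=u_2$. We put
\[
 C_{12}=-\ad_{u_1}^2-\ad_{u_2}^2,\qquad C_3=-\ad_{u_3}^2 .
\]

\begin{definition}[Block]
A \emph{block} of type $\alpha\geq1$ is such a Lie algebra $\fb$ with two triples $u,u'$, for which the following conditions hold, and also hold with $u$ and $u'$ interchanged.
\begin{enumerate}[label=(B\arabic*)]
 \item The triples are orthogonal to each other, and together they generate $\fb$.
 \item $C_{12}u'_j=\alpha u'_j$ and $C_3u'_j=u'_j$ for $j=1,2$, while $C_{12}u'_3=2u'_3$ and $C_3u'_3=0$.
 \item For $j=1,2$, the vector $[u_3,u'_j]$ is orthogonal to all $[u_i,u'_k]$ with $(i,k)\neq(3,j)$.
\end{enumerate}
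We denote by $\Pi\subset\fb$ the orthogonal complement of the two triples.
\end{definition}
By (B2), $[u_3,u'_1]$ and $[u_3,u'_2]$ are unit vectors. By (B1) and the invariance of the inner product,
\begin{equation}\label{normalbracket}
 [u_i,u'_j]\in\Pi\qquad\text{for all }i,j .
\end{equation}

\begin{lemma}\label{blocks}
For $m\geq4$, the Lie algebra $\so(3)^m$ underlies a block of type $1$. For $m\geq2$, the Lie algebra $\su(3)^m$ underlies a block of type $5$.
\end{lemma}
\begin{proof}
Let $\mathfrak k$ be $\so(3)$ or $\su(3)$, with the inner product $-\frac12\tr(vv')$. It contains the triple
\[
 L_1=E_{32}-E_{23},\qquad L_2=E_{13}-E_{31},\qquad L_3=E_{21}-E_{12}.
\]
Put $R(\beta)=\exp(\beta L_3)$, $R_1=\diag(1,-1,-1)$, $R_2=\diag(-1,1,-1)$ and $J=\diag(1,1,i)$. We choose matrices $g_p$ and weights $\kappa_p$ with $\sum_{p=1}^m\kappa_p=1$ as follows.
\begin{itemize}
 \item For $\mathfrak k=\so(3)$, let $g_p=R\big(\frac{2\pi p}{m-2}\big)$ and $\kappa_p=\frac1{2(m-2)}$ for $p\leq m-2$. Let $g_{m-1}=R_1$, $g_m=R_2$ and $\kappa_{m-1}=\kappa_m=\frac14$.
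 \item For $\mathfrak k=\su(3)$, let $g_p=JR\big(\frac{\pi p}m\big)$ and $\kappa_p=\frac1{2(m-1)}$ for $p\leq m-1$. Let $g_m=JR_1$ and $\kappa_m=\frac12$.
\end{itemize}
On $\fb=\mathfrak k^m$ we multiply the inner product of the $p$-th factor by $\kappa_p$. Then
\[
 u_i=(L_i,\dots,L_i),\qquad u'_i=(\Ad_{g_1}L_i,\dots,\Ad_{g_m}L_i)
\]
are triples. Let $\fp=\spn\{L_1,L_2\}$ and $\fp'=\Ad_J\fp$. The plane $\fp'$ lies in $\so(3)^\perp\subset\su(3)$, which is the five-dimensional irreducible $\so(3)$-module. Both $\Ad_{g_p}$ and its inverse map $L_3$ to $\varepsilon_pL_3$ with $\varepsilon_p=\pm1$. They map $\fp$ to $\fp$ in the first case, and to $\fp'$ in the second.

(B2). The operator $-\ad_{L_3}^2$ is the identity on $\fp$ and $\fp'$. The Casimir operator $-\sum\ad_{L_i}^2$ equals $2$ on $\so(3)$ and $6$ on $\so(3)^\perp$. This gives (B2) with $\alpha=1$ and $\alpha=5$, respectively. To interchange $u$ and $u'$, apply the automorphism $(\Ad_{g_p}^{-1})_p$ of $\fb$.

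(B1). In both cases $\sum\kappa_p\varepsilon_p=0$. In the first case, $\sum\kappa_p\Ad_{g_p}$ also vanishes on $\fp$. In the second, $\fp'\perp\so(3)$. So the triples are orthogonal.

The subalgebra they generate projects onto each factor, since $\so(3)$ is maximal in $\su(3)$. Suppose that it is proper. By Goursat's lemma, its projection to some pair of factors $p\neq q$ is the graph of an automorphism $\sigma$ of $\mathfrak k$. Then $\sigma L_i=L_i$ and $\sigma\Ad_{g_p}L_i=\Ad_{g_q}L_i$ for all $i$. In the first case this gives $g_p=g_q$, which is false. In the second case $\sigma=\pm\mathrm{id}$ on $\so(3)^\perp$ by Schur's lemma. So the rotation $g_q^{-1}g_p$ acts as $\pm\mathrm{id}$ on $\fp$, and equals $1$ or $R(\pi)$. This is false as well.

(B3). The isometric automorphism $\Ad_{R(\pi)}$, applied in every factor, fixes $u_3,u'_3$ and changes the sign of $u_1,u_2,u'_1,u'_2$. So $[u_3,u'_j]\perp[u_i,u'_k]$ for $i,j,k\leq2$. By (B2), $[u_3,u'_3]=0$ and $([u_3,u'_1],[u_3,u'_2])=(C_3u'_1,u'_2)=0$. Finally, $u_3$ and $u'_3$ differ in the $p$-th factor by the sign $\varepsilon_p$. Hence
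\[
 ([u_3,u'_j],[u_i,u'_3])=([u'_3,u'_j],[u_i,u_3])=0 .
\]
These arguments are symmetric in $u$ and $u'$.
\end{proof}

\subsection{The Gauß Equations of a Chain}

\begin{definition}[Chain]
Consider a path or a cycle with an even number of vertices, at least four. Call the vertices alternately positive and negative. To each vertex $\nu$ of valency two attach a block $\fb_\nu$, and assign its two triples to the two edges at $\nu$. To each end vertex attach $\fb_\nu=\so(3)$ with the triple $(L_i)$, and put $\Pi_\nu=0$. These data form a \emph{chain for} $\fg$ if we are given isometric isomorphisms
\[
 \fg^+\cong\bigoplus_{\nu\text{ positive}}\fb_\nu,\qquad \fg^-\cong\bigoplus_{\nu\text{ negative}}\fb_\nu .
\]
\end{definition}

Every edge $e$ has a triple $(u_{e,i})$ in $\fg^+$ and a triple $(\bar u_{e,i})$ in $\fg^-$. Given numbers $\theta_e,\psi_e>0$, we consider the boost of these two orthonormal families with
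\[
 \theta_{e,1}=\theta_{e,2}=\theta_e,\qquad\theta_{e,3}=\psi_e .
\]
We write $e\sim e'$ if $e$ and $e'$ are distinct edges with a common vertex. This vertex is unique, and we let $\alpha_{ee'}$ be the type of its block. Put $r_e=\cosh\theta_e-1$, $t_e=\cosh\psi_e-1$ and
\begin{equation}\label{N}
 N_e=\tfrac12\sum_{e'\sim e}(\alpha_{ee'}r_{e'}+t_{e'}),\qquad N'_e=\sum_{e'\sim e}r_{e'} .
\end{equation}

\begin{proposition}\label{chaingauss}
The boost of a chain satisfies \eqref{codazzi}. The only components of $\Rc$ which can be non-zero are
\begin{equation}\label{chaineq}
\begin{split}
 2\Rc(w^-_{e,j},w^+_{e,j})&=\big(1-\exp(-\psi_e)\cosh\theta_e\big)\sinh\theta_e-N_e\sinh\theta_e\qquad(j=1,2),\\
 2\Rc(w^-_{e,3},w^+_{e,3})&=\exp(-\psi_e)\sinh^2\theta_e-N'_e\sinh\psi_e .
\end{split}
\end{equation}
\end{proposition}
\begin{proof}
Two distinct edges have at most one common vertex. So their triples commute in $\fg^+$ or in $\fg^-$. Consequently, only pairs of indices from the same edge contribute to $F$. Thus $F$ is as in \eqref{codazzi}, with
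\[
 \phi_{e,1}=\phi_{e,2}=\sinh\theta_e\sinh\psi_e,\qquad\phi_{e,3}=\sinh^2\theta_e .
\]
Next we apply $P$ to $u_{e,i}$. Let $\{i,j,k\}=\{1,2,3\}$. The terms of \eqref{PF} involving only the edge $e$ multiply $u_{e,i}$ by
\[
 r_{e,j}+r_{e,k}+r_{e,j}r_{e,k}=y_{e,j}y_{e,k}-1 .
\]
All other terms of the second sum vanish, by \eqref{normalbracket} and the orthogonality of the triples. In the first sum, there remains the edge $e'$ which shares the positive vertex of $e$, if there is one. By (B2), it multiplies $u_{e,i}$ by $\alpha_{ee'}r_{e'}+t_{e'}$ if $i\leq2$, and by $2r_{e'}$ if $i=3$. The same holds for $\bar P$ at the negative vertex. So \eqref{codazzi} holds, with
\[
 \rho_{e,j}+\bar\rho_{e,j}=2(\cosh\theta_e\cosh\psi_e-1+N_e)\quad(j=1,2),\qquad
 \rho_{e,3}+\bar\rho_{e,3}=2(\sinh^2\theta_e+N'_e).
\]
Now apply Lemma \ref{gausscodazzi}.
\end{proof}

The two triples of $e$ span a $\cG$-invariant subalgebra $\fe\cong\so(3)\oplus\so(3)$, and \eqref{chaineq} is its Gauß equation \eqref{gauss}. The first term in each line is intrinsic. In the second line it is positive, so $\fe$ itself is never generalised Ricci flat. The terms containing $N_e$ and $N'_e$ are exterior, and they are negative. Proposition \ref{degree} in the appendix shows that the two can be balanced on all edges at once. This gives the following.

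\begin{corollary}\label{chainflat}
For every chain there are $\theta_e,\psi_e>0$ whose boost is generalised Ricci flat.
\end{corollary}

\subsection{The Holonomy of a Chain}

\begin{proposition}\label{chainhol}
For every chain and all $\theta_e,\psi_e>0$, we have $\fa_\pm=\so(V_\pm)$.
\end{proposition}
\begin{proof}
The definition of a chain is symmetric in the two signs, so it suffices to treat $\fa=\fa_+$. Let $W_e=\spn\{w^+_{e,1},w^+_{e,2},w^+_{e,3}\}$. Then $V_+$ is the sum of the $W_e$ and of the $\Pi_\nu$ with $\nu$ positive. For $\nu$ negative, $\Pi_\nu\subset V_-$. When two edges $e\sim e'$ are fixed, we write $w_i,u_i,\bar u_i,c_i,s_i$ for $w^+_{e,i},u_{e,i},\dots$, and use primes for $e'$.

\emph{Step 1: rotations.} Let $e,e'$ meet at a negative vertex $\nu$, and let $z\in\Pi_\nu$. By \eqref{Aa}, $A_z$ lies in $W_e\wedge W_{e'}$, and
\begin{equation}\label{negvertex}
 \langle A_zw_i,w'_j\rangle=-s_is'_j\,(z,[\bar u_i,\bar u'_j]).
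\end{equation}
By \eqref{normalbracket} we may take $z=[\bar u_3,\bar u'_j]$ or $z=[\bar u'_3,\bar u_j]$. Then (B3) gives
\begin{equation}\label{rotations}
 w_3\wedge w'_j\in\fa,\qquad w'_3\wedge w_j\in\fa\qquad(j=1,2).
\end{equation}
Hence $\fa$ contains $\so(W_0)$ for $W_0=\spn\{w_3,w'_1,w'_2\}$. Every chain has such a vertex. Fix one, and let $W$ be the smallest $\fa$-invariant subspace containing $W_0$. By Lemma \ref{growth}, we have to show that $W=V_+$.

\emph{Step 2: if $e\sim e'$ are any adjacent edges and $w_3\in W$, then $W_e+W_{e'}\subset W$.} Suppose first that the common vertex $\nu$ is negative. By \eqref{rotations}, $w'_1,w'_2\in W$. By (B2), $z=[\bar u_i,\bar u'_1]$ is non-zero for some $i\leq2$. By \eqref{negvertex}, the vector $A_zw'_1\in W\cap W_e$ has a non-zero $w_i$-component. Applying $w'_3\wedge w_i$ gives $w'_3\in W$. Then $w_1,w_2\in W$ by \eqref{rotations}.

Suppose now that $\nu$ is positive. Then $\bar u_i$ and $\bar u'_j$ commute. With $a_i=w^-_{e,i}$ and $a'_j=w^-_{e',j}$ we get
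\begin{equation}\label{posvertex}
 A_{a'_j}w_i=s'_jc_i\,[u'_j,u_i]\in\Pi_\nu,\qquad A_{a_i}z=s_i\,[u_i,z]_+\quad(z\in\Pi_\nu).
\end{equation}
So if $w_i\in W$, then $[u_i,u'_j]\in W$ and $(\ad^2_{u_i}u'_j)_+\in W$ for all $j$. The same holds with $e$ and $e'$ interchanged. Note that $(u_i)_+=c_iw_i$ and $(u'_j)_+=c'_jw'_j$. We now use (B2) three times. From $w_3\in W$ we get $w'_1,w'_2\in W$. From these we get $W_e\subset W$. From $w_1,w_2\in W$ we get $W_{e'}\subset W$.

\emph{Step 3: conclusion.} The graph is connected, so $W$ contains every $W_e$ by Step 2. Let $\nu$ be a positive vertex of valency two, and put $S=\{z\in\fb_\nu\mid z_+\in W\}$. This space contains both triples, so it is the sum of their span and of $\Pi_\nu\cap W$. By \eqref{posvertex} and its counterpart with $e,e'$ interchanged, $S$ is invariant under all $\ad_{u_i}$ and $\ad_{u'_j}$. By (B1), $S=\fb_\nu$. Hence $\Pi_\nu\subset W$, and $W=V_+$.
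\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $G=\SU(3)$ take the boost of Theorem \ref{su3thm}. For the other groups we build a chain from the blocks of Lemma \ref{blocks}, placing one copy of each block at a positive vertex and one at a negative vertex.
\begin{itemize}
 \item If $k\geq5$ and $l=0$, take the path with four vertices and the block $\so(3)^{k-1}$.
 \item If $k=1$ and $l\geq2$, take the same path and the block $\su(3)^l$.
 \item If $k\geq4$ and $l\geq2$, take the cycle with four vertices and the blocks $\so(3)^k$ and $\su(3)^l$.
 \item If $k=0$ and $l\geq4$, take the same cycle and the blocks $\su(3)^2$ and $\su(3)^{l-2}$.
\end{itemize}
In each case, we give $\fg$ the inner product determined by the chain. Corollary \ref{chainflat} provides a solution of \eqref{soliton} with $[H]\neq0$. Part (i) follows from Proposition \ref{holonomy}, whose hypothesis holds by Theorem \ref{su3thm} and Proposition \ref{chainhol}. Since $b_2(G)=0$, Corollary \ref{finite} gives (ii). Finally, $\dim G=3k+8l$. Every $n\geq42$ is of one of the forms $3k$ with $k\geq5$, $3k+16$ with $k\geq4$, or $3k+32$ with $k\geq4$.
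\end{proof}

\begin{remark}
The generalised Einstein equations of \cite{CS} also require the generalised scalar curvature $\Sc$ to vanish. For constant generalised metrics, $\Sc$ is constant \cite[Section 4]{SV}. On a solution of \eqref{soliton} it equals $\frac16|H|^2+\Delta f-|\dd f|^2$, so integration against $\mu$ gives $\Sc=\gamma^2>0$. Therefore $(G\times\R,\,g+\dd t^2,\,H,\,f+\gamma t)$ is a complete solution of the generalised Einstein equations. For $G=\SU(3)$, its product with a time line solves the NS-NS supergravity equations in dimension ten.
\end{remark}

\section{Appendix: Solving the Gauß Equations}\label{secapp}

The argument below is of the type of Krasnosel'skii's theorem on the expansion of a cone \cite{Kr}. Some care is needed because the equations also have degenerate solutions with all $\theta_e=0$, to which Proposition \ref{chainhol} does not apply.

\begin{proposition}\label{degree}
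For every chain there are $\theta_e,\psi_e>0$ for which all right-hand sides in \eqref{chaineq} vanish.
\end{proposition}
\begin{proof}
We use the variables $r_e$ and $q_e=\exp(\psi_e)-1$. Then $\sinh^2\theta_e=r_e(2+r_e)$ and $t_e=q_e^2/(2(1+q_e))$. For positive values of the variables, the equations are equivalent to
\begin{equation}\label{fixed}
 r_e=\omega_eN'_e,\qquad q_e=r_e+(1+q_e)N_e,\qquad\text{where }\ \omega_e=\frac{q_e(2+q_e)}{2(2+r_e)} .
\end{equation}
The right-hand sides define a continuous map $T$ of the closed positive orthant, with coordinates $z=(r,q)$, into itself. We extend $T$ to the whole space by replacing each coordinate with its absolute value. For $\delta\geq0$ put
\[
 \Phi_\delta(z)=z-T(z)-\delta\,(1,\dots,1).
\]
We use the norm $\|z\|=\max_e\max\{2|r_e|,|q_e|\}$.

\emph{Step 1: a non-zero fixed point.} At a zero of $\Phi_\delta$, all coordinates are at least $\delta$, and $q_e\geq(1+q_e)N_e$. So $N_e<1$ for all $e$. Every edge has a neighbour and $\alpha_{ee'}\geq1$. Hence \eqref{N} gives $r_e<2$ and $t_e<2$ for all $e$. Thus all zeros lie in an open ball $B_R$ which does not depend on $\delta$, and there are none for large $\delta$. By homotopy invariance of the Brouwer degree, $\deg(\Phi_\delta,B_R,0)=0$ for all $\delta\geq0$.

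Near the origin, $T(z)=(0,(|r_e|)_e)+O(\|z\|^2)$. So there is $\varepsilon\in(0,R)$ with $\|T(z)\|\leq\frac34\|z\|$ for $\|z\|\leq\varepsilon$. If $\delta<\varepsilon/8$, then $\|\Phi_\delta(z)-z\|<\|z\|$ on $\partial B_\varepsilon$, so $\deg(\Phi_\delta,B_\varepsilon,0)=1$. Therefore $\Phi_\delta$ has a zero $z_\delta$ with $\varepsilon<\|z_\delta\|<R$. Along a sequence of positive $\delta\to0$, these zeros converge to a solution $z\neq0$ of \eqref{fixed} with non-negative coordinates.

\emph{Step 2: $r\neq0$ at $z$.} Suppose that all $r_e$ vanish at $z$. Then $q\neq0$, and \eqref{fixed} gives
\[
 \sum_{e'\sim e}t_{e'}=\frac{2q_e}{1+q_e}.
\]
Since the graph is connected, all $q_e$ are positive. Consequently, at $z$,
\[
 \frac{t_e}{\omega_e}=\frac{2q_e}{(1+q_e)(2+q_e)}<\sum_{e'\sim e}t_{e'}\qquad\text{for all }e .
\]
By continuity, $t_e/\omega_e<\sum_{e'\sim e}t_{e'}$ also holds at $z_\delta$ for small $\delta$ in our sequence. But at $z_\delta$ we have $r_e>0$ and $r_e\geq\omega_eN'_e$. As the relation $\sim$ is symmetric,
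\[
 \sum_er_e\frac{t_e}{\omega_e}\geq\sum_et_eN'_e=\sum_er_e\sum_{e'\sim e}t_{e'} .
\]
This is a contradiction.

\emph{Step 3: positivity.} Suppose that $r_{e'}>0$ at $z$, and let $e\sim e'$. Then $N_e>0$ and $N'_e>0$. So \eqref{fixed} gives first $q_e>0$, and then $r_e>0$. By Step 2 and connectedness, all $r_e$ are positive, and so are all $q_e\geq r_e$.
\end{proof}

\end{document}
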